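\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\oG}{\overline{G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}

\theoremstyle{definition}
\newtheorem{Defi}{Definition}
\newtheorem{Rem}[Defi]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lem}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}

\title[Automorphism groups of CM curves]{Coleman's conjecture for curves with an automorphism group not of hyperelliptic type}
\author{Claude}
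\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every genus $g\ge5$, for all but finitely many curves with CM Jacobian, the automorphism group is a central extension of a finite subgroup of $\PGL_2(\CC)$ by a group of order at most two. For any other group $G$, no family of Galois covers with group $G$ and genus at least five contains a Shimura variety of positive dimension, whatever the base and the branching. The bound $g\ge 5$ is optimal.
\end{abstract}

\maketitle

\section*{Introduction}

Coleman conjectured in \cite{coleman} that for each $g\ge4$ only finitely many curves of genus $g$ have a Jacobian with complex multiplication. By the Andr\'e--Oort theorem \cite{tsimerman}, this says that no Shimura subvariety of $\cA_g$ of positive dimension is generically contained in the locus $\cJ_g$ of Jacobians of smooth curves. The statement fails for $g\le7$, and nearly all known counterexamples come from Galois covers, see \cite{moor}, and \cite{bhps} for two of another kind. Among them are the infinitely many Shimura curves in genus four that Grushevsky and M\"oller \cite{grmo} found inside Pirola's Hurwitz space \cite{pirola}.

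Much work has gone into deciding when an entire family of Galois covers is a Shimura variety, see \cite{moonen,mozu,fgp,fpp,fgs}. Coleman's question asks for more, since a family that is not a Shimura variety may still contain one. For hyperelliptic curves of genus $g\ge8$ this is excluded in \cite{luzuo,moonenred}, and in a recent preprint Chen \cite{chen} proves the conjecture for $g\ge1000$.

In this paper we answer the question in every genus $g\geq5$ for all Galois groups outside a short list. We call a finite group \emph{spherical} if it embeds in $\PGL_2(\CC)$, or equivalently in $\SO(3)$. Such a group is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. We say that a finite group is \emph{of hyperelliptic type} if its quotient by some central subgroup of order at most two is spherical.

\begin{Thm}\label{thm:main}
Let $g\ge5$ and let $G$ be a finite group that is not of hyperelliptic type. No Shimura subvariety of $\cA_g$ of positive dimension is generically contained in the locus of Jacobians of smooth curves with a faithful action of $G$.

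Consequently, for each $g\ge5$, all but finitely many curves of genus $g$ with CM Jacobian have an automorphism group of hyperelliptic type.
\end{Thm}

The theorem covers the genera $5$, $6$ and $7$, where Coleman's conjecture is false in general. It does not extend to genus four: the curves $y^3=x^6+tx^3+1$, which lie in Pirola's Hurwitz space, admit an action of $(\ZZ/3)^2$ and form a Shimura curve \cite[\S5]{moor}. For covers of elliptic curves, or of curves of higher genus, no exception remains.

\begin{Cor}\label{cor:hurwitz}
Let $G$ be a finite group that is not of hyperelliptic type. For every $g\ge2$, only finitely many curves of genus $g$ with CM Jacobian are Galois covers with group $G$ of a curve of positive genus.
\end{Cor}

Our starting point consists of two results of \cite{chen} that hold in every genus, recalled in Theorem~\ref{thm:chen}. One reduces the problem to Shimura curves. The other bounds the rank of the varying part of the Hodge structure when the lift to $\cM_g$ is unramified. We do not use the part of \cite{chen} that needs $g\ge1000$. We should also say what we do not prove: the full conjecture is expected for all $g\ge8$, and our argument gives nothing for groups of hyperelliptic type, the trivial group included.

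\subsection*{Notation}
We work over $\CC$. Shimura subvarieties are special subvarieties in the sense of \cite{moor}. We use the same letter for a family of curves over a complete curve and for its general fiber. For a semistable family $Y$ we write $\lambda_Y$ for the degree of the Hodge bundle, $\kappa_Y$ for the self-intersection of the relative dualizing sheaf, and $\delta_Y=\sum\delta_i$ for the degree of the boundary. Thus $12\lambda_Y=\kappa_Y+\delta_Y$. These numbers scale with the degree of a base change, and we make such base changes freely when comparing them.

\medskip
In Section~1 we attach to a Shimura curve an orthogonal representation $W$ of the automorphism group, and reduce to $\dim W\le4$. In Section~2 we treat the case where $W$ is not faithful, which means that some Prym variety is constant, as in Pirola's family. In Section~3 we treat the faithful case and finish the proof.

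\section{The representation attached to a Shimura curve}

Let $S$ be a Shimura curve generically contained in $\cJ_g$, let $C$ be the curve corresponding to a very general point of $S$, and put $G=\Aut(C)$. The derived group of the Mumford--Tate group of $C$ is isogenous to $\operatorname{Res}_{F/\QQ}\SL_1(\cQ)$. Here $\cQ$ is a quaternion algebra over a totally real field $F$, split at exactly one real place $\sigma_1$. Under the corresponding factor $\SL_2(\RR)$ we have
\[
H^1(C,\RR)=(V\otimes W)\oplus H_0,
\]
where $V$ is the standard representation, $W$ is a Euclidean multiplicity space and $H_0$ is a trivial representation. We put $r=\dim W\ge1$. Since $G$ commutes with the Mumford--Tate group, it acts orthogonally on $W$.

We recall the construction of \cite[\S\S2.1--2.3]{chen}. After adding level structure to $S$, there are a smooth complete curve $B$, a finite set of cusps $\Sigma\subset B$, a map $B\setminus\Sigma\to S$ of degree at most two, and a semistable family $C$ over $B$ whose Jacobians are those parametrized by $S$. We call this map the \emph{Torelli lift}. The fibers outside $\Sigma$ are of compact type, and those over $\Sigma$ have toric rank $r$. The Hodge bundle is $A\oplus U$, where $U$ is flat unitary, and $A$ is the tensor product of a line bundle of degree $\mu>0$ with a flat unitary bundle with fiber $W_\CC$. At a general point, the Kodaira--Spencer class is a quadratic form on $H^0(K_C)$ with radical $U$, hence of rank $r$.

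\begin{Thm}[{Chen \cite[Theorem~1.4, \S2.2, (2.3), Theorem~4.1]{chen}}]\label{thm:chen}
Let $g\ge2$.
\begin{enumerate}
\item[(a)] Every Shimura subvariety of positive dimension generically contained in $\cJ_g$ contains a Shimura curve generically contained in~$\cJ_g$.
\item[(b)] If the Torelli lift is ramified at a point, the stable fiber over that point has an automorphism acting as $-1$ on $H^1$.
\item[(c)] If the Torelli lift is unramified, then $\deg\Omega^1_B(\log\Sigma)=2\mu$, $r\le4$ and $g\le21$. If moreover $\Sigma\ne\emptyset$, then $r\le3$.
\end{enumerate}
\end{Thm}

The monodromy is trivial modulo the level, while $G$ injects modulo the level. So the monodromy centralizes $G$, and $G$ acts on the family over $B$. For a subgroup $K\subset G$, the Jacobian of $C/K$ is an isogeny factor of that of $C$. The description of the Hodge bundle and of the toric ranks therefore applies to $C/K$, with $W^K$ in place of $W$. In particular
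\begin{equation}\label{eq:quot}
\lambda_{C/K}=\mu\dim W^K,\qquad C/K\text{ is isotrivial}\iff W^K=0 .
\end{equation}

\begin{Lem}\label{lem:parity}
Let $K\subset G$. If $\Sigma=\emptyset$, then $\dim W^K$ is even. If $\Sigma\ne\emptyset$ and the genus of $C/K$ exceeds $\dim W^K$, then after a finite base change the Jacobian of $C/K$ has a nonzero constant part.
\end{Lem}

\begin{proof}
The space $H^1(C/K,\QQ)$ is a rational representation of the group $\operatorname{Res}_{F/\QQ}\SL_1(\cQ)$. At $\sigma_1$ only the standard and the trivial representation occur, and by Galois conjugation the same holds at every place. So each complex constituent has the form $\bigotimes_{\sigma\in T}V_\sigma$. If $\sigma_1\in T$, it contributes $2^{|T|-1}$ to $\dim W^K$.

If $\Sigma=\emptyset$, then $\cQ$ is a division algebra. The isotypic part for $T=\{\sigma_1\}$ is defined over $\sigma_1(F)$ and is a $\cQ$-module, so its multiplicity is even. If $\Sigma\ne\emptyset$, then $\cQ=M_2(\QQ)$. The trivial constituents then form a rational sub-Hodge structure with finite monodromy.
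\end{proof}

\begin{Prop}\label{prop:ram}
If the Torelli lift is ramified, then $G$ is of hyperelliptic type.
\end{Prop}

\begin{proof}
Let $C_0$ be the stable fiber at a ramification point, and let $\sigma$ be the automorphism from Theorem~\ref{thm:chen}(b). Automorphisms of a stable curve of compact type act faithfully on $H^1$, so $\sigma$ commutes with $G$. The dual graph of $C_0$ is a tree, so $G$ preserves a vertex or an edge. After a base change of degree two ramified at this point, each edge is divided into an even number of segments in the minimal regular model. Hence $G$ preserves a component $C_v$ of the special fiber of that model.

The action on $C_v$ is faithful. Indeed, an element that fixes $C_v$ pointwise also acts trivially on the base. Being of finite order, it acts trivially on the tangent space of the surface at a general point of $C_v$, and so it is the identity.

If $C_v$ is rational, $G$ is spherical. Otherwise $\sigma$ preserves $C_v$ and acts as $-1$ on $H^1(C_v)$. Then $G$ acts on $C_v/\sigma\cong\PP^1$ with a central kernel of order at most two.
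\end{proof}

We will need the following case of the method of Xiao \cite{xiao}, compare \cite[Proposition~2.1]{chen}.

\begin{Lem}\label{lem:slope}
Let $Y=C/K$ have genus $h\ge2$, with $W^K\ne0$. Let $e$ be the degree of the moving part of the linear system $A^K\subset H^0(K_Y)$ on the general fiber. Then $e\ge2\dim W^K-2$ and
\[
\kappa_Y\ge(2h-2+e)\mu ,
\]
and the latter inequality is strict if $e<2h-2$.
\end{Lem}

\begin{proof}
The first inequality is Clifford's theorem. On the minimal regular model write $\omega=M+Z$, where $Z$ is the fixed divisor of $A^K$, and let $\Phi$ be a fiber. Outside finitely many points, a line bundle of class $M-\mu\Phi$ is a quotient of a flat unitary bundle, so this class is nef. Hence $(\omega-\mu\Phi)(M-\mu\Phi)\ge0$, which says that $\omega M\ge(2h-2+e)\mu$. Finally $\omega$ is nef, and positive on horizontal curves by \cite{arakelov}. So $\omega Z\ge0$, with strict inequality if $e<2h-2$.
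\end{proof}

\section{Cyclic covers with constant Prym variety}

Let $N$ be the kernel of $G\to\OO(W)$, and suppose in this section that $N\ne1$. Choose a subgroup $K\subset N$ of prime order $p$. Let $h$ be the genus of $Y=C/K$, and let $s$ be the number of branch points of $C\to Y$. By \eqref{eq:quot} we have $h\ge r$ and $\lambda_Y=\lambda_C=r\mu$, and the Prym variety of $C\to Y$ is isotrivial. After a base change the branch points are sections. Let $\psi_i$ be the degree of the cotangent line at the $i$-th one, on the stable model of $Y$ in which only this point is marked.

\begin{Lem}\label{lem:cover}
We have
\begin{equation}\label{eq:cover}
\kappa_Y+\sum_{i=1}^s\psi_i\le\frac{12\,r\mu}{p+1}.
\end{equation}
If $s=0$ and some stable fiber of $Y$ has a separating node, the inequality is strict.
\end{Lem}

\begin{proof}
Mark all ramification points on $C$ and all branch points on $Y$. The stable models then form a family of admissible covers. Let $\tilde\psi$ be the total degree of the cotangent lines on this model of $Y$. Let $\delta'$ and $\delta''$ count, with thickness, its nodes over which the cover is ramified and unramified. The total cotangent degree of $C$ is then $\tilde\psi/p$, and its boundary degree is $\delta'/p+p\delta''$.

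The log dualizing sheaf of a pointed family has self-intersection $12\lambda-\delta+\psi$, and that of $C$ is the pullback of that of $Y$. Comparing the two gives
\[
12\lambda_C=12p\,\lambda_Y+\bigl(p-\tfrac1p\bigr)(\tilde\psi-\delta').
\]
Since $\lambda_C=\lambda_Y=r\mu$, we get $\delta'-\tilde\psi=12p\,r\mu/(p+1)$. Let $\delta_{0,I}$ be the degree of the divisor of rational tails carrying the set $I$ of marked points. The comparison formulas for forgetful maps \cite[Chapter~XVII]{acg} give
\[
\tilde\psi=\sum_i\psi_i+\sum_I|I|\,\delta_{0,I},\qquad
\delta'+\delta''=\delta_Y+\sum_I\delta_{0,I}.
\]
Hence $\delta'-\tilde\psi\le\delta_Y-\sum\psi_i-\delta''$. Substituting $\delta_Y=12r\mu-\kappa_Y$ proves \eqref{eq:cover}. If $s=0$, the cyclic cover is unramified over every separating node, so such a node makes $\delta''$ positive.
\end{proof}

\begin{Rem}
The curves of \cite{grmo} have $p=s=3$ and $h=r=1$, and they give equality in \eqref{eq:cover}.
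\end{Rem}

We combine the lemma with three known inequalities for a non-isotrivial semistable family $Y$ of genus $h\ge2$ with smooth general fiber.
\begin{itemize}
\item (Moriwaki \cite{moriwaki}) $(8h+4)\lambda_Y\ge h\delta_0+\sum_{i\ge1}4i(h-i)\delta_i$.
\item (Xiao \cite{xiao}) If the Jacobian has a nonzero constant part, then $\kappa_Y\ge4\lambda_Y$.
\item (Tan \cite{tan}) If the set $\Delta\subset B$ of singular fibers is nonempty, then $\kappa_Y<(2h-2)\deg\Omega_B^1(\log\Delta)$.
\end{itemize}

\begin{Prop}\label{prop:list}
Suppose that the Torelli lift is unramified and $N\ne1$. Then $\Sigma\ne\emptyset$ and $h=r$. If $g\ge5$, then
\[
(h,p,s)\in\{(1,5,2),\ (3,2,0),\ (3,2,2),\ (3,3,0)\},
\]
and in the last case $Y$ is hyperelliptic.
\end{Prop}

\begin{proof}
If $\Sigma=\emptyset$, then $Y$ is non-isotrivial with all fibers of compact type, so $h\ge2$. Moriwaki's inequality gives $\delta_Y\le\frac{2h+1}{h-1}\lambda_Y\le5\lambda_Y$. Thus $\kappa_Y\ge7r\mu$, which contradicts \eqref{eq:cover}. So $\Sigma\ne\emptyset$, and $r\le3$ by Theorem~\ref{thm:chen}(c).

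If no stable fiber of $Y$ has a separating node, the singular fibers lie exactly over $\Sigma$. Tan's inequality over the original base $B$ thus shows that for $h\ge2$
\begin{equation}\label{eq:tan}
\text{no separating nodes}\quad\Longrightarrow\quad\kappa_Y<(4h-4)\mu .
\end{equation}

Suppose that $h>r$. By Lemma~\ref{lem:parity} and Xiao's inequality, $\kappa_Y\ge4r\mu$. Since each $\psi_i$ is positive, Lemma~\ref{lem:cover} forces $p=2$, $s=0$, $\kappa_Y=4r\mu$, and the absence of separating nodes. By \eqref{eq:tan} we get $h>r+1$, and also $e<2h-2$ in Lemma~\ref{lem:slope}. That lemma now gives $4r>2h+2r-4$, that is $h<r+2$. This is a contradiction, so $h=r$.

The Hodge bundle of $Y$ is now semistable of slope $\mu$. It maps nontrivially to the cotangent line along each section, so $\psi_i\ge\mu$. For $h\ge2$, Moriwaki's inequality gives $\kappa_Y\ge(4h-4)\mu$, with equality only if there is no separating node. By \eqref{eq:tan}, equality is impossible. Therefore \eqref{eq:cover} yields
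\[
4h-4+s\le\frac{12h}{p+1},\qquad\text{with strict inequality for }h=2,3 .
\]
We have $g=p(h-1)+1+s(p-1)/2$, where $s\ne1$, and $s$ is even if $p=2$. The solutions with $g\ge5$ are the four listed.

In the last case $\kappa_Y\le9\mu$. If $Y$ were not hyperelliptic, the hyperelliptic divisor $9\lambda-\delta_0-3\delta_1$ of $\overline{\cM}_3$ would have nonnegative degree, so $\kappa_Y\ge9\mu+2\delta_1$. Then $\delta_1=0$ and $\kappa_Y=9\mu$, contradicting \eqref{eq:tan}.
\end{proof}

\begin{Prop}\label{prop:kernel}
If the Torelli lift is unramified, $N\ne1$ and $g\ge5$, then $G$ is of hyperelliptic type.
\end{Prop}

\begin{proof}
By Proposition~\ref{prop:list}, $r$ is $1$ or $3$. If $r=1$, then $g=5$ and every subgroup of prime order of $N$ has order $5$. As $C/N$ has positive genus, the Riemann--Hurwitz formula gives $8\ge\frac45|N|$, so $N=\ZZ/5$. Since $G/N\subset\OO(1)$, the group $G$ is cyclic or dihedral.

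Let $r=3$. The curve $C/N$ has genus at least three and is dominated by $Y$, so $N=K$. The group $\oG=G/N$ acts faithfully on $Y$ and lies in $\OO(3)=\SO(3)\times\{\pm1\}$. If $p=2$ and $-1\notin\oG$, then $\oG$ is spherical and we are done. If $p=3$, the hyperelliptic involution of $Y$ lifts to the \'etale cyclic cover $C$, and the lift inverts $N$. So in the remaining cases $Y$ is hyperelliptic and $\oG=\Gamma\times\{\pm1\}$, where $\Gamma$ acts faithfully on $Y/\{\pm1\}=\PP^1$.

Every fiber of $Y$ has toric rank $0$ or $3$. Consequently the eight branch points in $\PP^1$ cannot be of the form
\begin{equation}\label{eq:clusters}
aP\cup a^{-1}P',
\end{equation}
with fixed four-element sets $P\subset\PP^1\setminus\{\infty\}$ and $P'\subset\PP^1\setminus\{0\}$ and a nonconstant function $a$ on a cover of $B$. Indeed, the fiber at a zero of $a$ would consist of two elliptic curves meeting twice, which has toric rank one.

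If $\Gamma$ had an element of order $n\ge3$, this element would have at least two free orbits of branch points, because $Y$ varies. So $n$ is $3$ or $4$, and $Y$ is given by $y^2=x(x^3-a^3)(x^3-a^{-3})$ or by $y^2=(x^4-a^4)(x^4-a^{-4})$. Both are of the form \eqref{eq:clusters}. Hence $\Gamma\subset(\ZZ/2)^2$. For $p=3$ it follows that $G\cong S_3\times(\ZZ/2)^k$ with $k\le2$, which is of hyperelliptic type. For $p=2$ we are done unless $\oG=(\ZZ/2)^3$, and we now exclude this.

Point stabilizers on $Y$ are cyclic. So the orbits of $(\ZZ/2)^3$ have at least four points, which gives $s=0$, and $\Gamma$ acts freely on the eight branch points. The \'etale double cover $C\to Y$ corresponds to a $\Gamma$-invariant partition of these points into two sets of even size, necessarily $4+4$. Its Prym variety is the product of the elliptic curves branched over the two parts \cite{mumford}. So both parts have constant cross-ratio.

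Choose the coordinate so that $\Gamma$ is generated by $x\mapsto-x$ and $x\mapsto1/x$. If the parts were the two $\Gamma$-orbits, $Y$ would be isotrivial. So their stabilizer has order two, and we may take it to be generated by $x\mapsto-x$. The parts are then $\{\pm a,\pm b\}$ and $\{\pm a^{-1},\pm b^{-1}\}$, with $b/a$ constant. This is again of the form \eqref{eq:clusters}.
\end{proof}

\section{Faithful representations of dimension four}

Until the end of the proof of Proposition~\ref{prop:minus} we assume that the Torelli lift is unramified, that $r=4$, and that $G$ acts faithfully on $W$. By Theorem~\ref{thm:chen}(c) we have $\Sigma=\emptyset$ and $g\le21$. An element of $\OO(4)$ of determinant $-1$ has a fixed space of odd dimension, so $G\subset\SO(4)$ by Lemma~\ref{lem:parity}. We identify $W$ with the quaternions, so that
\[
\SO(4)/\{\pm1\}=\SO(3)\times\SO(3),
\]
the two factors coming from left and right multiplication.

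That all fibers are of compact type will be used as follows. Let $K\subset G$ be abelian, and consider a fiber of the stable model of $C/K$ pointed by the branch points. Then:
\begin{itemize}
\item[$(*)$] If on each side of a node the inertia groups of the marked points generate $K$, then the monodromy around the node generates $K$.
\end{itemize}
Indeed, the preimage of each side is connected, so the two preimages can meet only once.

\begin{Lem}\label{lem:rational}
Let $K_1\ne K_2$ be commuting subgroups of $G$ of odd prime orders $p$ and $q$, with $W^{K_1}=W^{K_2}=0$. Then $Y=C/K_1K_2$ is rational.
\end{Lem}

\begin{proof}
By \eqref{eq:quot}, the families $Y$ and $C/K_i$ are isotrivial. Suppose that $Y$ has positive genus. Each cover $C/K_i\to Y$ is either unramified, or is the quotient of a fixed curve of genus at least two. So its branch set $P_i$ is constant up to automorphisms of $Y$. The branch set of $C\to Y$ is $P_1\cup P_2$, and it must vary in moduli.

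It follows that $Y$ has genus one, that both $P_i$ are nonempty, and that we may take $P_1$ fixed and $P_2$ translated by a nonconstant map from the base to $Y$. In particular $P_1$ and $P_2$ are disjoint on the general fiber. Each has at least two points, since the covers are cyclic.

If $p\ne q$, then $2g-2\ge2q(p-1)+2p(q-1)\ge44$, contradicting $g\le21$. If $p=q$, consider a fiber where a point of $P_2$ meets a point of $P_1$. A node separates these two points from all the others. As $K_1K_2$ is not cyclic, this contradicts $(*)$.
\end{proof}

\begin{Lem}\label{lem:pp}
The group $G$ contains no subgroup $(\ZZ/p)^2$ with $p$ an odd prime.
\end{Lem}

\begin{proof}
Such a subgroup $K$ acts on $W_\CC$ by characters $\chi_1^{\pm1},\chi_2^{\pm1}$, where $\chi_1,\chi_2$ are independent. Of its $p+1\ge4$ subgroups of order $p$, only the kernels of $\chi_1$ and $\chi_2$ have nonzero fixed vectors. By Lemma~\ref{lem:rational}, $C/K=\PP^1$.

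Take four branch points among which no inertia group occurs three times. They can be split into two pairs, each having two different inertia groups. If their cross-ratio were nonconstant, it would take each of the values $0,1,\infty$. Some node would then separate the two pairs, contradicting $(*)$. So all such cross-ratios are constant.

If at least three inertia groups occur, fix three points with distinct inertia groups. Every other branch point is then constant. If only two occur, each occurs at least twice, say at $x,x'$ and at $y,y'$. These four points are constant in a suitable coordinate. So is any further point, by comparison with $x,y,y'$ or with $x,x',y$. In both cases $C$ is isotrivial, a contradiction.
\end{proof}

\begin{Prop}\label{prop:nominus}
If $-1\notin G$, then $G$ is spherical.
\end{Prop}

\begin{proof}
Suppose not. The group $G$ embeds in $\SO(3)\times\SO(3)$, and neither projection is injective. So the normal subgroups $N_1,N_2\subset G$ of left and of right multiplications are both nontrivial. Their orders are odd, because $-1$ is the only unit quaternion of order two. Hence they are cyclic, and the $i$-th projection of $G$ lies in the normalizer $\OO(2)$ of $N_i$. Let $\varepsilon_i\colon G\to\{\pm1\}$ be the sign by which $G$ acts on $N_i$.

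If $\varepsilon_1=\varepsilon_2$, the common kernel lies in $\SO(2)\times\SO(2)$. It contains no $(\ZZ/p)^2$: for odd $p$ by Lemma~\ref{lem:pp}, and for $p=2$ because $|N_1|$ is odd. So it is cyclic, and $G$ is cyclic or dihedral, contrary to our assumption.

We may therefore assume that some $\iota\in G$ centralizes $N_1$ and inverts $N_2$. Choose subgroups $K_i\subset N_i$ of prime orders $p$ and $q$. Then $p\ne q$ by Lemma~\ref{lem:pp}, so $K=K_1K_2$ is cyclic. Also $W^{K_i}=0$, so $C/K=\PP^1$ by Lemma~\ref{lem:rational}.

The branch points of $C/K_2\to\PP^1$ form a constant configuration, since $C/K_2$ is isotrivial, and there are at most three of them if its genus is at most one. So $C\to\PP^1$ has a further branch point $x$, with inertia group $K_2$. The monodromy at $\iota(x)$ is the inverse of that at $x$, and in particular $\iota(x)\ne x$.

Let $\chi$ be any faithful character of $K$, with exponents $\theta_1,\dots,\theta_n\in(0,1)$ at the branch points. The eigenspaces of $\chi^{\pm1}$ in $H^0(K_C)$ are complete linear systems on $\PP^1$, of vector space dimensions $\sum\theta_j-1$ and $\sum(1-\theta_j)-1$. The points $x$ and $\iota(x)$ contribute $1$ to each sum, and the remaining points contribute a positive integer. So both eigenspaces are nonzero. Multiplication of polynomials is surjective, so their products span the $(n-3)$-dimensional cotangent space of $\cM_{0,n}$. Hence the Kodaira--Spencer form pairs them nontrivially, and $\chi$ occurs in $W_\CC$. But there are $(p-1)(q-1)\ge8$ faithful characters, while $\dim W=4$.
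\end{proof}

\begin{Prop}\label{prop:minus}
If $-1\in G$, then $\oG=G/\{\pm1\}$ is spherical.
\end{Prop}

\begin{proof}
Suppose not. Then $|\oG|\ge8$, and by Lemma~\ref{lem:pp} the group $\oG\subset\SO(3)\times\SO(3)$ contains no $(\ZZ/p)^2$ with $p$ odd. It acts faithfully on $D=C/\{\pm1\}$, so the genus $d$ of $D$ is positive. By \eqref{eq:quot}, after a base change $D$ is a constant family with constant action of $\oG$, and the branch points of $C\to D$ are sections.

Write the branch divisor as $M+P$, where $M$ consists of the $m>0$ nonconstant sections and $P$ of the $f$ constant ones. If $d=1$ and $\oG$ acts by translations, we choose the trivialization so that one branch point is constant. The group $\oG$ permutes the sections in $M$ freely, so $|\oG|$ divides $m$.

We claim that \emph{every point $x\in D$ whose stabilizer has even order lies in $P$}. Otherwise take a fiber in which a section of $M$ passes through $x$. The stabilizer permutes the sections through $x$ freely, so their number is even. The double cover therefore has trivial monodromy around the node that separates them from $D$. There are branch points on the other side too, because $\oG$ is not cyclic and so does not fix $x$. This contradicts $(*)$.

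Let $\eta$ be the square root of $M+P$ that defines the cover. The anti-invariant differentials on $C$ are the sections $\alpha$ of $K_D+\eta$. At a general point of the base, the Kodaira--Spencer form on them is
\[
\alpha\longmapsto\sum_{x\in M}c_x\,\alpha(x)^2,
\]
where $c_x\ne0$ is, in suitable local trivializations, the velocity of $x$. Put $L=M-\eta$, a line bundle of degree $(m-f)/2$. By Serre duality the image of the evaluation map $H^0(K_D+\eta)\to\CC^m$ has codimension $h^0(L)$. Since the form has rank four, we get
\begin{equation}\label{eq:rank}
m-2h^0(L)\le4 .
\end{equation}
In particular $h^0(L)\ge2$.

\emph{Suppose first that $L$ is special on the general fiber.} Then $d\ge2$, and Clifford's theorem with \eqref{eq:rank} gives $m+f\le12$. So $M$ is a single orbit. The orders $9$, $10$ and $11$ are excluded by our assumptions on $\oG$, so $m=|\oG|$ is $8$ or $12$.

Assume that $D/\oG$ is rational. If $m=8$, there are at least three orbits with nontrivial stabilizer. Each has at least two points and lies in $P$, so $f\ge6$, which is too large. If $m=12$, then $f=0$, so $\oG$ is generated by elements of order three. Then $\oG=A_4$ is spherical.

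So $D/\oG$ has positive genus. As $M$ is the pullback of a moving point of $D/\oG$, the class $2L=M-P$ varies. If $m+f=12$, equality holds in Clifford's theorem, which leaves only finitely many choices for $L$. Hence $m=8$ and $f\in\{0,2\}$. If $f=2$, then $D\to D/\oG$ has a single branch point, with monodromy of order four. This monodromy is a product of commutators, which is impossible in a group of order eight.

So $f=0$ and $\oG$ acts freely on $D$. Then $d\ge9$ and $g=2d+3$, which forces $g=21$. Every orbit of $G$ on $C$ has $8$ or $16$ points. The base divisor of $A$ is invariant, so the number $e>0$ of Lemma~\ref{lem:slope} is divisible by $8$. That lemma gives $\kappa_C>48\mu=12\lambda_C$, which is absurd.

\emph{Suppose now that $L$ is nonspecial.} By the Riemann--Roch theorem, \eqref{eq:rank} becomes
\[
f+2d-2\le4 .
\]
If $D$ is hyperelliptic of genus $2$ or $3$, the hyperelliptic involution has at least six fixed points. By the claim it is not in $\oG$, so $\oG$ embeds in $\PGL_2(\CC)$. If $D$ is a plane quartic, then $f=0$. Every involution of $D$ has fixed points, so $|\oG|$ is odd. Then $\oG$ lies in a product of two cyclic groups and contains no $(\ZZ/p)^2$, so it is cyclic.

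There remains the case $d=1$. Here $\oG=T\rtimes\ZZ/n$, with $T$ a group of translations and $n\in\{1,2,3,4,6\}$. If $n=1$, our choice of trivialization gives $f\ge|\oG|\ge8$, which is too large. If $n$ is even, there are $|T|$ involutions with linear part $-1$, and their sets of four fixed points are disjoint. So $4|T|\le f\le4$ and $\oG$ is cyclic.

If $n=3$, then $3$ does not divide $|T|$, since otherwise $\oG$ would contain $(\ZZ/3)^2$. Hence $T$ is the commutator subgroup. Each projection of $\oG$ to $\SO(3)$ is solvable with abelianization of order dividing three, so it is trivial, $\ZZ/3$ or $A_4$. Thus $T$ is killed by $2$, and $\oG$ is $\ZZ/3$ or $A_4$. In every case we have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Jacobians of curves with a faithful action of a given finite group form a closed subset of $\cJ_g$. By Theorem~\ref{thm:chen}(a), a counterexample would contain a Shimura curve $S$ generically contained in this subset. Subgroups of groups of hyperelliptic type are of hyperelliptic type. So it suffices to show that the full automorphism group $G$ of the very general curve $C$ of $S$ is of hyperelliptic type.

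If the Torelli lift is ramified, this is Proposition~\ref{prop:ram}. Otherwise $r\le4$. If $W$ is not faithful, Proposition~\ref{prop:kernel} applies. If $W$ is faithful and $r\le3$, then $G\subset\SO(3)\times\{\pm1\}$. If $W$ is faithful and $r=4$, we conclude by Propositions~\ref{prop:nominus} and~\ref{prop:minus}.

For the second statement, recall that only finitely many groups act in genus $g$. If infinitely many curves with CM Jacobian admitted an action of the same group, then by \cite{tsimerman} the Zariski closure of their Jacobians would have a component that is a Shimura subvariety of positive dimension. By the first statement, the group is of hyperelliptic type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hurwitz}]
Every group of order less than $16$, except $(\ZZ/3)^2$, is of hyperelliptic type. For a cover of genus $g\geq2$ of a curve of positive genus, the Riemann--Hurwitz formula gives $g-1\ge|G|/4$, and it gives $g\ge7$ if $G=(\ZZ/3)^2$. So $g\ge5$, and Theorem~\ref{thm:main} applies.
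\end{proof}

\begin{Rem}
The assumption $g\ge5$ was used only in Section~2, after the first assertion of Proposition~\ref{prop:list}. So in any genus, a Shimura curve of Jacobians whose generic automorphism group is not of hyperelliptic type is non-compact, and parametrizes cyclic covers with constant Prym variety. The exceptions in genus at most four thus all come from the mechanism that underlies \cite{grmo}.
\end{Rem}

\end{document}
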